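\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sC}{\mathcal C}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Smooth hypersurface models of motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which motivic spheres have the $\A^1$-homotopy type of a smooth scheme, answering a question of Asok, Doran and Fasel. The sphere $S^i\wedge\G^{\wedge j}$ has a smooth model exactly when $1\le i\le j$, or $i=0$ and $j\le1$. In these cases it is represented by an explicit affine hypersurface of dimension $i+j$ over $\Z$. We also prove that every finite motivic space becomes a smooth affine hypersurface after smashing with a suitable motivic sphere. As an application, we characterize the motivic spectra that are bigraded suspensions of smooth schemes.
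\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Every finite CW complex has the homotopy type of an open manifold. This paper concerns the corresponding problem in motivic homotopy theory: which finite motivic spaces have the $\A^1$-homotopy type of a smooth scheme? There are obstructions, and no algebraic version of a regular neighbourhood is available to produce examples. We solve the problem for spheres, and we solve it for all finite motivic spaces up to suspension. In both cases the models are hypersurfaces in affine space.

We fix a nonzero Noetherian ring $R$ of finite Krull dimension, for instance $\Z$ or a field. We write $S^i$ for the simplicial sphere and $T=\A^1/\G\simeq S^1\wedge\G\simeq\mathbb P^1$ for the Tate sphere.

\subsection{Motivic spheres vs. smooth schemes}
Morel and Voevodsky \cite{MV} showed that $\A^n\setminus 0$ is equivalent to $S^{n-1}\wedge\G^{\wedge n}$. The same then holds for the split affine quadric of dimension $2n-1$. Asok, Doran and Fasel \cite{ADF} asked which of the spheres $S^i\wedge\G^{\wedge j}$ have smooth models. They proved that the split affine quadric of dimension $2n$ is a model for $S^n\wedge\G^{\wedge n}$, and that there is no model if $i>j$. This left open the range $j\ge i+2$, where the answer was expected to be negative. It turns out to be positive unless $i=0$.

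\begin{thm}\label{thm:spheres}
Let $i,j\ge0$. The sphere $S^i\wedge\G^{\wedge j}$ has the $\A^1$-homotopy type of a smooth $R$-scheme if and only if
\[
1\le i\le j\qquad\text{or}\qquad (i,j)\in\{(0,0),(0,1)\}.
\]
If $i\ge1$ and $s=j-i\ge1$, it is equivalent to the smooth hypersurface
\begin{equation}\label{eq:Q}
Q_{i,j}\colon\quad u_1v_1+\dots+u_iv_i+x_1+\dots+x_s+z\,x_1\cdots x_s=1
\end{equation}
in $\A^{i+j+1}_R$.
\end{thm}

For $s=1$, equation \eqref{eq:Q} defines the odd-dimensional quadric. The first new case is the fourfold $uv+x+y+xyz=1$, which is a model for $S^1\wedge\G^{\wedge3}$. No smooth affine model can have relative dimension less than $i+j$, by Artin's vanishing theorem for the \'etale cohomology of a geometric fiber.

The exception at $i=0$ is an unstable phenomenon. We shall see in Proposition~\ref{prop:Ws} that $\G^{\wedge j}$ agrees with a smooth hypersurface after one simplicial suspension.

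\subsection{Finite motivic spaces vs. hypersurfaces}
A motivic space is called \emph{finite} if it can be built from smooth schemes by finitely many homotopy pushouts. The attaching maps may be arbitrary maps in the $\A^1$-homotopy category. A pointed motivic space is finite if its underlying space is.

Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO} studied the representability problem beyond spheres. They proved that the $T$-suspension of a pointed smooth affine scheme has a smooth affine model. Our second result applies to spaces that are not given as schemes.

\begin{thm}\label{thm:finite}
Let $\sX$ be a finite pointed motivic space over $R$. There is an integer $s\ge0$ such that, for every sufficiently large $n$, the space
\[
T^{\wedge n}\wedge\G^{\wedge s}\wedge\sX
\]
is equivalent to a pointed smooth hypersurface in an affine space over $R$.
\end{thm}

Neither factor can be omitted. By Theorem~\ref{thm:spheres}, the space $\sX=S^1$ requires $s>0$, and $\sX=\G^{\wedge2}$ requires $n>0$. We do not determine the least possible $s$ and $n$ for a general $\sX$. The proof does not use resolution of singularities.

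Theorem~\ref{thm:finite} leads to the following criterion in the stable category. Let $\SH(R)^c$ denote the category of compact motivic spectra.

\begin{cor}\label{cor:stable}
For $E\in\SH(R)$, the following are equivalent.
\begin{enumerate}
\item $E\simeq\Sigma^{p,q}\Sigma^\infty W$ for some $p,q\in\Z$ and some pointed smooth scheme $W$.
\item The same holds with $W$ a smooth hypersurface in an affine space.
\item $E$ is compact, and its class in $K_0(\SH(R)^c)$ lies in the subgroup generated by the classes of $\Sigma^{2n,n}\Sigma^\infty_+X$, with $X$ smooth and $n\in\Z$.
\end{enumerate}
In particular, $E\oplus\Sigma^{1,0}E$ satisfies these conditions for every compact $E$.
\end{cor}

\subsection{Overview of proofs}
Both theorems rest on one construction, given in \S\ref{sec:pair}. Let $U\subset\A^n$ be the complement of the zero set of $f_1,\dots,f_r$, and let $H=\{t=0\}$ be a hyperplane transversal to that zero set. Then the hypersurface $t=\sum z_lf_l$ is smooth, and after one suspension it is the mapping cone of $U\cap H\to U$. For $r=1$, these hypersurfaces are affine modifications in the sense of Kaliman and Zaidenberg \cite{KZ}. In \S\ref{sec:spheres} we take $U$ to be a torus and obtain Theorem~\ref{thm:spheres}. The suspension is absorbed by the construction of \cite{ADO}.

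The same construction realizes, up to suspension, the cone of the inclusion of any smooth principal divisor. To prove Theorem~\ref{thm:finite}, we bring an arbitrary finite space into this form. In \S\ref{sec:finite} we represent it stably by a singular affine scheme, glued from smooth schemes along closed subschemes. An explicit sequence of blow-ups turns this scheme into a normal crossing divisor. In \S\ref{sec:snc} we show how to trade a normal crossing divisor for a single smooth principal divisor in a torus bundle.

\subsection*{Notations and conventions}
Schemes are separated and of finite type over $R$. Smoothness, products and differentials are taken over $R$ unless another base is named. A function $t$ on a smooth scheme \emph{cuts out a smooth divisor} if $dt$ vanishes nowhere on $\{t=0\}$; this locus may be empty. A \emph{smooth hypersurface} is such a divisor in an affine space.

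We regard motivic spaces and spectra as $\infty$-categories, so all colimits are homotopy colimits. For a map $A\to B$ of unpointed spaces, $B/A$ is the cofiber of $A_+\to B_+$. We point $\G$ by $1$ and write $\Sigma=S^1\wedge-$. On spectra, $\Sigma^{1,1}$ and $\Sigma^{2,1}$ denote smashing with $\G$ and with $T$.

\section{Preliminaries: cofibers, purity and the six operations}\label{sec:prelim}

This section collects the standard facts that we need. Since Theorem~\ref{thm:spheres} is an unstable statement, we keep track of every suspension.

\subsection{Cofibers}
Let $A\to B\to C$ be a cofiber sequence of pointed motivic spaces. If $A\simeq *$, then $B\simeq C$. If $B\simeq *$, then $C\simeq\Sigma A$. If $C\simeq *$, then $\Sigma A\simeq\Sigma B$, because $C\to\Sigma A\to\Sigma B$ is again a cofiber sequence.

A commutative square
\begin{equation}\label{eq:square}
\begin{CD}
A' @>>> B'\\
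@VVV @VVV\\
A @>>> B
\end{CD}
\end{equation}
of unpointed spaces has a \emph{total cofiber}, which can be computed in two ways:
\begin{equation}\label{eq:total}
\cof(A/A'\to B/B')\simeq\cof(B'/A'\to B/A).
\end{equation}
We refer to \eqref{eq:square} as a map of pairs $(B',A')\to(B,A)$.

\subsection{Purity}
Let $Z\subset X$ be a closed immersion of smooth schemes with normal bundle $N$. Homotopy purity \cite[\S3, Thm.~2.23]{MV} gives an equivalence
\[
X/(X\setminus Z)\simeq\Th(N).
\]
Call a morphism $g\colon X'\to X$ of smooth schemes \emph{transversal} to $Z$ if $Z'=X'\times_XZ$ is smooth and its normal bundle maps isomorphically to $g^*N$. The purity equivalence is natural for such morphisms (see \cite[\S3.5]{Ho}).

The next lemma is the hypersurface case of the main result of \cite{ADO}. We include the short proof, which is valid over $R$.

\begin{lem}\label{lem:susp}
Let $W=\{F=0\}\subset\A^n$ be a smooth hypersurface, pointed by $w\in W(R)$. Then $W^+=\{uv=F\}\subset\A^{n+2}$ is a smooth hypersurface, and $W^+\simeq T\wedge W$ as pointed spaces.
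\end{lem}

\begin{proof}
Smoothness is clear. The function $u$ cuts out the smooth divisor $W\times\A^1$ in $W^+$, with complement $\G\times\A^n$. The line $\A^1\to W^+$, $u\mapsto(u,0,w)$, is transversal to this divisor. It gives a map of pairs
\[
(\A^1,\G)\to(W^+,\G\times\A^n).
\]
As $\G\to\G\times\A^n$ is an equivalence, the left side of \eqref{eq:total} is $W^+/\A^1\simeq W^+$. By purity, the right side is the cofiber of $T\wedge\{w\}_+\to T\wedge W_+$, which is $T\wedge W$.
\end{proof}

\subsection{The stable category}\label{sec:stable}
Finite pointed motivic spaces are compact, and for two such spaces one has
\begin{equation}\label{eq:SW}
[\Sigma^\infty\sX,\Sigma^\infty\sY]=\varinjlim_n\,[T^{\wedge n}\wedge\sX,\,T^{\wedge n}\wedge\sY]
\end{equation}
by \cite[Thm.~5.2]{Vo}. Hence a stable equivalence between them comes from an equivalence $T^{\wedge n}\wedge\sX\simeq T^{\wedge n}\wedge\sY$ for all large $n$.

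In \S\ref{sec:snc} and \S\ref{sec:finite} we use the six operations on $\SH$, for which we refer to \cite{Ay}, \cite{CD} and \cite{Ho}. For a closed immersion $\iota$ with open complement $\jmath$, there are localization sequences
\[
\iota_*\iota^!F\to F\to\jmath_*\jmath^*F
\qquad\text{and}\qquad
\jmath_!\jmath^*F\to F\to\iota_*\iota^*F.
\]
The functor $\iota^!$ commutes with smooth pullback.

For $q\colon Z\to\Spec R$, put $\omega_Z=q^!\one$ and $h(Z)=q_!\omega_Z$. This defines a covariant functor $h$ from schemes to $\SH(R)$. If $q$ is smooth, then $\omega_Z$ is invertible and the left adjoint $q_\sharp$ of $q^*$ is $q_!(-\otimes\omega_Z)$. Thus $h$ agrees with $\Sigma^\infty_+$ on smooth schemes. By localization, $h$ satisfies Mayer--Vietoris for finite closed covers.

\section{The hypersurface associated to a pair}\label{sec:pair}

We now give the construction which turns mapping cones into smooth hypersurfaces. We treat open subsets of affine space first, and then arbitrary smooth divisors cut out by a function.

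\subsection{Open subsets of affine space}\label{sec:open}
Let $A$ be an affine space, let $t$ be a member of a system of affine coordinates on $A$, and let $H=\{t=0\}$. Let $f_1,\dots,f_r\in\sO(A)$, and let $U\subset A$ be the complement of their common zero set. We assume that there are open subsets
\[
U=U_0\subset U_1\subset\dots\subset U_m=A
\]
and closed subschemes $B_a\subset U_a$ with support $U_a\setminus U_{a-1}$ such that, for $1\le a\le m$:
\begin{enumerate}
\item $B_a$ is smooth and every $f_l$ restricts to zero on it;
\item $t$ cuts out a smooth divisor in $B_a$.
\end{enumerate}
Define
\[
W=\{t=z_1f_1+\dots+z_rf_r\}\subset A\times\A^r.
\]
We embed $H$ in $W$ by $z=0$, and we point $W$ by an $R$-point of $H$.

\begin{prop}\label{prop:key}
The scheme $W$ is a smooth hypersurface, and
\[
\Sigma W\simeq\Sigma\bigl(U/(U\cap H)\bigr)\simeq\cof\bigl(H/(U\cap H)\to A/U\bigr).
\]
\end{prop}

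\begin{proof}
Put $F=t-\sum z_lf_l$. At a point over $U$, some $\partial F/\partial z_l$ is nonzero. On $B_a\times\A^r$, the function $F$ restricts to $t$, which cuts out a smooth divisor there. Hence $W$ is a smooth hypersurface and is transversal to each $B_a\times\A^r$.

Let $W_a\subset W$ be the preimage of $U_a$, and let $H_a=H\cap U_a$. The complement of $W_{a-1}$ in $W_a$ is the smooth scheme $(B_a\cap H)\times\A^r$. By transversality, its normal bundle in $W_a$ is the pullback of the normal bundle $N_a$ of $B_a$ in $U_a$. Likewise, the normal bundle of $B_a\cap H$ in $H_a$ is the restriction of $N_a$. So $H_a\to W_a$ is transversal to $(B_a\cap H)\times\A^r$, and purity identifies the map $H_a/H_{a-1}\to W_a/W_{a-1}$ with the zero section
\[
\Th(N_a|_{B_a\cap H})\to\Th(N_a|_{B_a\cap H})\wedge\A^r_+.
\]
This is an equivalence. By \eqref{eq:total}, the map $W_{a-1}/H_{a-1}\to W_a/H_a$ has contractible cofiber, so its suspension is an equivalence. Composing these maps for $1\le a\le m$, we get
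\[
\Sigma(W_0/H_0)\simeq\Sigma(W/H).
\]

The projection $W_0\to U$ is a Zariski locally trivial bundle of affine spaces, and it restricts to the identity on $H_0=U\cap H$. Therefore $W_0/H_0\simeq U/(U\cap H)$. Since $H$ is contractible, $W/H\simeq W$. This gives the first equivalence. The second is \eqref{eq:total} for the map of pairs $(H,U\cap H)\to(A,U)$, because $A/H\simeq *$.
\end{proof}

\subsection{Smooth principal divisors}
Let $Y$ be a smooth quasi-projective scheme of constant relative dimension. Suppose that $t\in\sO(Y)$ cuts out a smooth divisor $X$.

\begin{prop}\label{prop:divisor}
There are an integer $c\ge0$ and a pointed smooth hypersurface $W$ such that $\Sigma W\simeq T^{\wedge c}\wedge(Y/X)$.
\end{prop}

\begin{proof}
Replacing $Y$ by a torsor under a vector bundle, and $t$ by its pullback, does not change $Y/X$. By Jouanolou's lemma \cite{Jo}, we may therefore assume that $Y$ is affine. Passing to the total space of a vector bundle whose sum with the tangent bundle is free, we may also assume that the tangent bundle of $Y$ is free.

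Choose a closed embedding of $Y$ in an affine space $A$ for which $t$ is one of the coordinates. Its normal bundle is stably free. After adding coordinates, it is free of some rank $c$. Let $f_1,\dots,f_r$ generate the ideal of $Y$. The assumptions of \S\ref{sec:open} hold with $m=1$ and $B_1=Y$. Proposition~\ref{prop:key} and purity give
\[
\Sigma W\simeq\cof\bigl(H/(H\setminus X)\to A/(A\setminus Y)\bigr)
\simeq\cof\bigl(T^{\wedge c}\wedge X_+\to T^{\wedge c}\wedge Y_+\bigr).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:spheres}}\label{sec:spheres}

We first compute the quotient of a torus by a hyperplane section. The construction of the models and the exclusion of the remaining spheres then occupy one subsection each.

\subsection{A torus modulo a hyperplane}
For $s\ge0$, put
\[
\Pi_s=\{x_1+\dots+x_s=1\}\subset\G^s,\qquad C_s=\G^s/\Pi_s.
\]
Thus $\Pi_0$ is empty and $C_0=S^0$. The following lemma is a motivic counterpart of Hattori's description of generic hyperplane arrangements \cite{Ha}.

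\begin{lem}\label{lem:torus}
There is an equivalence $\Sigma C_s\simeq S^1\wedge\G^{\wedge s}$.
\end{lem}

\begin{proof}
Let $s\ge1$. The function $t=1-x_1-\dots-x_{s-1}$ cuts out the smooth divisor $X=\Pi_{s-1}$ in $Y=\G^{s-1}$. Its graph is a map of pairs
\[
(Y,\,Y\setminus X)\to(Y\times\A^1,\,Y\times\G),
\]
which is transversal to $Y\times0$ and maps $Y\setminus X$ isomorphically onto $\Pi_s$. Since the graph $Y\to Y\times\A^1$ is an equivalence, the left side of \eqref{eq:total} is $\Sigma C_s$. By purity, the right side is the cofiber of $T\wedge X_+\to T\wedge Y_+$. Hence
\[
\Sigma C_s\simeq T\wedge C_{s-1}\simeq\G\wedge\Sigma C_{s-1},
\]
and the lemma follows by induction.
\end{proof}

\subsection{Existence of models}
For $s\ge1$, let $W_s\subset\A^{s+1}$ be defined by
\[
x_1+\dots+x_s+z\,x_1\cdots x_s=1.
\]

\begin{prop}\label{prop:Ws}
The scheme $W_s$ is a smooth hypersurface, and $\Sigma W_s\simeq S^1\wedge\G^{\wedge s}$.
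\end{prop}

\begin{proof}
In \S\ref{sec:open}, take $A=\A^s$, $t=1-x_1-\dots-x_s$ and the single function $f_1=x_1\cdots x_s$. Let $U_a$ be the open set where at most $a$ coordinates vanish. Let $B_a$ be the disjoint union of the coordinate tori on which exactly $a$ coordinates vanish. For $a<s$, the form $dt$ vanishes nowhere on $B_a$. The scheme $B_s$ is the origin, which misses $H$. So Proposition~\ref{prop:key} applies and gives $\Sigma W_s\simeq\Sigma C_s$. We conclude by Lemma~\ref{lem:torus}.
\end{proof}

Let $i\ge1$ and $s=j-i\ge1$. The scheme $Q_{i,j}$ is obtained from $W_s$ by applying the construction of Lemma~\ref{lem:susp} $i$ times. It is therefore a smooth hypersurface, and
\[
Q_{i,j}\simeq T^{\wedge i}\wedge W_s\simeq T^{\wedge(i-1)}\wedge\G\wedge\Sigma W_s\simeq S^i\wedge\G^{\wedge j}.
\]
For $i=j$, applying Lemma~\ref{lem:susp} repeatedly to $S^0=\{x(1-x)=0\}\subset\A^1$ recovers the quadrics of \cite{ADF}. For $(i,j)=(0,1)$ the model is $\G$. This proves the existence assertions of Theorem~\ref{thm:spheres}.

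\begin{remk}
Up to signs, $W_2$ is the cluster variety of type $A_2$. Its reduced cohomology is known to be one-dimensional, of degree two and weight four (see \cite{LS}). This agrees with Proposition~\ref{prop:Ws}.
\end{remk}

\subsection{Non-existence of models}
A model over $R$ yields one over every $R$-algebra. We may thus assume that $R=k$ is an algebraically closed field.

The case $i>j$ is due to \cite{ADF}. The motivic cohomology group $H^{i+j,j}$ of the sphere contains $\Z$, while $H^{p,q}$ of a smooth $k$-scheme vanishes for $p>2q$ by \cite[Thm.~19.3]{MVW}. The next lemma handles the remaining case and finishes the proof of Theorem~\ref{thm:spheres}.

\begin{lem}
If $j\ge2$, then $\G^{\wedge j}$ is not equivalent to a smooth $k$-scheme.
\end{lem}

\begin{proof}
For a connected smooth $k$-scheme $V$, let
\[
F(V)=\{*\}\sqcup(\sO(V)^\times\setminus\{1\})^j
\]
be the $j$-th smash power of the pointed set $\sO(V)^\times$. Extend $F$ to all smooth schemes by taking products over connected components.

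Any two nonempty connected members of a Nisnevich cover of a connected $V$ have nonempty fiber product over $V$. Moreover, units restrict injectively along dominant maps. A compatible family of sections of $F$ therefore consists either entirely of base points, or entirely of tuples of units, and these glue. So $F$ is a Nisnevich sheaf. It is $\A^1$-invariant because smooth $k$-schemes are reduced. Hence $F$ is the motivic space $\G^{\wedge j}$.

Suppose that $e\colon X\to F$ is an equivalence with $X$ smooth. Since $\G$ is $\A^1$-local, every unit on $X$ comes from a map $F\to\G$. Such a map is a unit $c\,x_1^{m_1}\cdots x_j^{m_j}$ on $\G^j$ which is constant on each subtorus $\{x_l=1\}$. As $j\ge2$, all exponents vanish. So all units on $X$, and hence on each of its components, are constant. By the description of $F$, the map $e$ factors through a finite disjoint union of copies of $\Spec k$. This makes $F$ a retract of a finite constant sheaf, which is impossible because $F(\G)$ is infinite.
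\end{proof}

\section{Normal crossing divisors vs. smooth divisors}\label{sec:snc}

Proposition~\ref{prop:divisor} applies to a single smooth principal divisor. In this section we reduce a simple normal crossing divisor to that case, at the cost of one factor $\G$ for each component. The construction is a form of Laumon's homogeneous Fourier transform \cite{La}. The proof uses an elementary case of the contraction principle for $\G$-actions \cite{Sp}.

\subsection{The torus bundle}\label{sec:bundle}
Let $Y$ be a smooth scheme and let $D_1,\dots,D_s$ be effective Cartier divisors on $Y$ with simple normal crossings over $R$. By this we mean that, near any point, local equations of the $D_l$ through that point define a smooth morphism to an affine space. Let $\jmath\colon V\to Y$ be the inclusion of the complement of their union.

Let $t_l$ be the canonical section of $\sO(D_l)$. Let $P\to Y$ be the $\G^s$-torsor of tuples $(w_1,\dots,w_s)$, where $w_l$ is a nowhere vanishing section of $\sO(-D_l)$. Put
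\[
\varphi=w_1t_1+\dots+w_st_s\in\sO(P),\qquad P'=\{\varphi=1\}.
\]
The fiberwise Euler vector field sends $\varphi$ to itself. So $\varphi-1$ cuts out a smooth divisor, and $P'$ is even smooth over $Y$. Define
\[
C=\cof(\Sigma^\infty_+P'\to\Sigma^\infty_+P)\in\SH(Y).
\]

\begin{prop}\label{prop:snc}
There is an equivalence $C\simeq\Sigma^{s,s}\jmath_*\one$ in $\SH(Y)$.
\end{prop}

\begin{proof}
Over $V$, the functions $w_lt_l$ identify $(P,P')$ with $V\times(\G^s,\Pi_s)$. By Lemma~\ref{lem:torus}, we have $\jmath^*C\simeq\Sigma^{s,s}\one$. It remains to show that $C\to\jmath_*\jmath^*C$ is an equivalence. Applying localization to the divisors one at a time, we see that it suffices to prove $\iota^!C=0$ for each inclusion $\iota\colon D_l\to Y$. We may take $l=s$.

This vanishing is local on $Y$ and is preserved by smooth pullback. Near a point of $D_s$, trivialize the line bundles so that $t_l=1$ whenever $D_l$ misses the point. The remaining $t_l$ define a smooth morphism to an affine space. We may therefore assume that $Y=Y_0\times\A^1$, that $t_s$ is the coordinate on $\A^1$, and that $t_1,\dots,t_{s-1}$ are functions on $Y_0$. Then $P=Y\times\G^s$. Let $\pi\colon Y\to Y_0$ be the projection, so that $\iota$ is its zero section.

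Consider the natural map
\[
\epsilon_F\colon\iota^!F=\pi_!\iota_*\iota^!F\to\pi_!F,\qquad F\in\SH(Y).
\]
It is an equivalence if $F=\iota_*G$. It is also an equivalence if $F=\pi^!G$, because it is then a section of the counit $\pi_!\pi^!G\to G$, which is invertible by homotopy invariance. Since $\pi^!=\Sigma^{2,1}\pi^*$, the same holds for $F=\pi^*G$.

We claim that $\epsilon_C$ is an equivalence. Let $\overline P=Y\times\G^{s-1}\times\A^1$ be obtained from $P$ by allowing $w_s=0$, and let $P_0\subset\overline P$ be the locus $w_s=0$. Let $\overline P{}'$ and $P_0'$ be the loci $\varphi=1$ in these schemes; they are smooth over $Y$. Let $\overline C$ and $C^0$ be the corresponding cofibers in $\SH(Y)$. The inclusion $\overline P{}'\to\overline P$ is transversal to $P_0$, so purity over $Y$ yields a cofiber sequence
\[
C\to\overline C\to\Sigma^{2,1}C^0.
\]
The equation of $P_0'$ does not involve $t_s$, so $C^0$ is a pullback from $Y_0$. Over the open set $t_s\ne0$, the scheme $\overline P{}'$ is a section of the $\A^1$-bundle $\overline P\to Y\times\G^{s-1}$. Thus $\overline C$ vanishes there and has the form $\iota_*G$. The claim follows.

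We now have $\iota^!C\simeq\pi_!C\simeq\Sigma^{-2,-1}\pi_\sharp C$. The object $\pi_\sharp C$ is the cofiber of $P'\to P$, viewed as a map of smooth $Y_0$-schemes. Since $w_s$ is a unit on $P$, the equation $\varphi=1$ can be solved uniquely for $t_s$. So $P'$ is a section of the $\A^1$-bundle $P\to Y_0\times\G^s$, and $\pi_\sharp C=0$.
\end{proof}

\subsection{Singular affine schemes}
Let $Z$ be a closed subscheme of an affine space $A$. By a \emph{log resolution} of $(A,Z)$ we mean a projective morphism $b\colon Y\to A$, with $Y$ and $D_1,\dots,D_s$ as in \S\ref{sec:bundle}, such that $V=b^{-1}(A\setminus Z)$ is dense in $Y$ and maps isomorphically to $A\setminus Z$.

\begin{cor}\label{cor:singular}
Suppose that $(A,Z)$ has a log resolution with $s$ divisors. Then there are an integer $c\ge0$ and a pointed smooth hypersurface $W$ such that
\[
\Sigma^\infty W\simeq\Sigma^{2c+s-1,\,c+s}\cof\bigl(h(Z)\to\one\bigr).
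\]
\end{cor}

\begin{proof}
Let $p$ and $a$ be the structure maps of $Y$ and $A$, and let $\jmath_0=b\circ\jmath$ be the inclusion of $V$ in $A$. Since $\omega_Y$ is invertible and $b$ is proper,
\[
p_\sharp\jmath_*\one\simeq p_!\jmath_*\omega_V\simeq a_!\jmath_{0*}\omega_V.
\]
Localization for $\omega_A$ identifies the last term with the cofiber of $h(Z)\to h(A)\simeq\one$. By Proposition~\ref{prop:snc},
\[
\Sigma^\infty(P/P')\simeq p_\sharp C\simeq\Sigma^{s,s}\cof\bigl(h(Z)\to\one\bigr).
\]
Now apply Proposition~\ref{prop:divisor} to the quasi-projective scheme $P$ and the function $\varphi-1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}\label{sec:finite}

In view of Corollary~\ref{cor:singular}, we have to represent a finite motivic space stably by an affine scheme with a log resolution. We pass from spaces to diagrams, and then from diagrams to schemes.

\subsection{Finite spaces as diagrams}
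By a \emph{diagram} we mean a functor from a finite partially ordered set to the category of smooth affine schemes.

\begin{lem}\label{lem:diagram}
Every finite motivic space is the colimit of a diagram.
\end{lem}

\begin{proof}
Motivic spaces form a localization $L$ of presheaves of spaces on smooth affine schemes. One inverts the projections $X\times\A^1\to X$, the maps expressing excision for affine Nisnevich squares, and the map from the empty presheaf to the empty scheme (see \cite[\S\S2--3]{AHW}).

Call a presheaf finite if it is obtained from the empty presheaf by attaching finitely many cells. Attaching a cell means forming a pushout along $X\times S^{n-1}\to X$, with $X$ smooth affine and $n\ge0$. Finite presheaves are compact and closed under pushouts, and all the maps listed above are maps of finite presheaves.

Let $G$ be a finite presheaf. By the small object argument, $LG$ is a filtered colimit of finite presheaves $G'$ under $G$ with $LG\simeq LG'$. Any map from a finite presheaf to $LG$ thus factors through some $G'$. It follows that the motivic spaces $LG$, with $G$ finite, are closed under pushouts. They include all smooth schemes by Zariski descent, hence all finite motivic spaces.

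It remains to show that colimits of diagrams, formed in presheaves, are closed under attaching cells. Let $G=\colim_{\alpha\in I}X_\alpha$. The space $G(X)$ is the nerve of the partially ordered set $I_X$ of pairs $(\alpha,x)$, with $\alpha\in I$ and $x\in X_\alpha(X)$. By simplicial approximation, a map $S^{n-1}\to G(X)$ is homotopic to the map induced by an order-preserving map $K\to I_X$, where $K$ is the set of faces of a triangulation of $S^{n-1}$. This consists of an order-preserving map $\psi\colon K\to I$ and compatible morphisms $X\to X_{\psi(\kappa)}$ for $\kappa\in K$.

Extend the orders of $I$ and $K$ to $I'=I\sqcup K\sqcup\{\infty\}$ as follows: $\kappa<\infty$ for all $\kappa\in K$, and $\kappa<\alpha$ if $\psi(\kappa)\le\alpha$. Extend the diagram by the constant value $X$ on $K\sqcup\{\infty\}$. Since $I'$ is the Grothendieck construction of $I\leftarrow K\to\{\infty\}$, the colimit over $I'$ is the pushout of $G\leftarrow X\times S^{n-1}\to X$.
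\end{proof}

\subsection{Diagrams as affine schemes}
Let $(X_\alpha)_{\alpha\in I}$ be a diagram with $I$ nonempty. Write $g_{\beta\alpha}\colon X_\alpha\to X_\beta$ for its maps, where $\alpha\le\beta$.

\begin{prop}\label{prop:glue}
There is a closed subscheme $Z$ of an affine space $A$ such that:
\begin{enumerate}
\item $h(Z)\simeq\colim_{\alpha\in I}\Sigma^\infty_+X_\alpha$, compatibly with the maps to $\one$;
\item $(A,Z)$ has a log resolution.
\end{enumerate}
\end{prop}

\begin{proof}
Choose closed embeddings $X_\beta\subset\A^{n_\beta}$ of codimension at least two, and put $E=\prod_\beta\A^{n_\beta}$. Define
\[
X'_\alpha=\{x\in E\mid x_\alpha\in X_\alpha\text{ and }x_\beta=g_{\beta\alpha}(x_\alpha)\text{ for all }\beta\ge\alpha\}.
\]
This is the product of $X_\alpha$ with an affine space. We have $X'_\alpha\subset X'_\beta$ for $\alpha\le\beta$, and the projections $X'_\alpha\to X_\alpha$ form an equivalence of diagrams.

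Let $\sC$ be the set of nonempty chains in $I$, ordered by inclusion. Let $\Delta\subset\A^{\sC}$ be the hyperplane $\sum_\sigma\lambda_\sigma=1$. For a nonempty subset $\tau\subset I$, let $\Delta_\tau\subset\Delta$ be defined by $\lambda_\sigma=0$ for all $\sigma\not\supset\tau$. It is an affine space if $\tau$ is a chain, and is empty otherwise. Put
\[
A=E\times\Delta,\qquad Z_\alpha=X'_\alpha\times\Delta_{\{\alpha\}},\qquad Z=\bigcup_\alpha Z_\alpha.
\]
The intersection $Z_\tau=\bigcap_{\alpha\in\tau}Z_\alpha$ is empty unless $\tau$ is a chain, and then it equals $X'_{\min\tau}\times\Delta_\tau$. Mayer--Vietoris and homotopy invariance give
\[
h(Z)\simeq\colim_{\tau\in\sC^{\rm op}}h(Z_\tau)\simeq\colim_{\tau\in\sC^{\rm op}}\Sigma^\infty_+X_{\min\tau}.
\]
The map $\min\colon\sC^{\rm op}\to I$ is cofinal. Indeed, the chains with $\min\tau\ge\alpha$ form the barycentric subdivision of the contractible partially ordered set $I_{\ge\alpha}$. This proves (1).

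For (2), we use the blow-up procedure of De Concini and Procesi \cite{DP}. List the chains as $\tau_1,\dots,\tau_s$ in order of non-increasing cardinality. Blow up the strict transforms of $Z_{\tau_1},\dots,Z_{\tau_s}$ in turn, and call the result $Y$. Let $D_l\subset Y$ be the strict transform of the $l$-th exceptional divisor. That this is a log resolution can be checked near each point $(x,\lambda)$ of $Z$.

The indices $\alpha$ with $(x,\lambda)\in Z_\alpha$ form a chain $\rho$, and we shrink $A$ so that it misses the other $Z_\alpha$. The $X'_\alpha$ with $\alpha\in\rho$ form a flag of smooth subschemes of $E$. They are therefore defined by subsets of one system of \'etale coordinates near $x$. Next choose $\sigma_0$ with $\lambda_{\sigma_0}\ne0$ at the given point. Then $\sigma_0\supset\rho$, and the $\lambda_\sigma$ with $\sigma\ne\sigma_0$ are coordinates on $\Delta$.

Together, these give an \'etale map to an affine space under which each $Z_\tau$, for $\tau\subset\rho$, is the preimage of a coordinate subspace. Let $F_\tau$ be the corresponding face of the positive orthant. The ray of the coordinate $\lambda_\sigma$ lies in $F_\tau$ exactly when $\sigma\not\supset\tau$. Hence $F_{\tau'}\subset F_\tau$ implies $\tau'\subset\tau$. By our ordering, no face in the list contains an earlier one. So each face is still a cone of the fan after the star subdivisions along the earlier faces, and its orbit closure is the strict transform of its coordinate subspace.

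Locally, $Y\to A$ is thus the \'etale base change of a sequence of toric blow-ups along smooth orbit closures. The resulting toric scheme is smooth over $R$, and the nonempty $D_l$ are the pullbacks of the distinct invariant divisors attached to the new rays. The cones containing no new ray are exactly the faces of the orthant containing no $F_\tau$. Hence the complement of $\bigcup D_l$ is the preimage of $A\setminus Z$ and maps isomorphically to it.
\end{proof}

\subsection{End of the proofs}
We can now assemble the preceding results.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Lemma~\ref{lem:diagram}, the unpointed space underlying $\sX$ is the colimit of a diagram. The index set is nonempty because $\sX$ has a point. Let $Z$ be given by Proposition~\ref{prop:glue}. The base point splits the map $\Sigma^\infty_+\sX\to\one$, so
\[
\cof\bigl(h(Z)\to\one\bigr)\simeq\Sigma^{1,0}\Sigma^\infty\sX.
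\]
Corollary~\ref{cor:singular} provides integers $c,s$ and a pointed smooth hypersurface $W$ with
\[
\Sigma^\infty W\simeq\Sigma^\infty(T^{\wedge c}\wedge\G^{\wedge s}\wedge\sX).
\]
By \eqref{eq:SW}, there is an equivalence of pointed spaces
\[
T^{\wedge m}\wedge W\simeq T^{\wedge(m+c)}\wedge\G^{\wedge s}\wedge\sX
\]
for all large $m$. The left side is a smooth hypersurface by Lemma~\ref{lem:susp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
The implications $(2)\Rightarrow(1)\Rightarrow(3)$ are clear. Let $\mathcal F\subset\SH(R)^c$ be the full subcategory of objects equivalent to $\Sigma^{p,q}\Sigma^\infty\sX$, with $\sX$ finite and $p,q\in\Z$. It is triangulated by \eqref{eq:SW}. It contains a set of compact generators, so every compact spectrum is a direct summand of one of its objects. By Thomason's classification of dense subcategories \cite[Thm.~2.1]{Th}, a compact spectrum belongs to $\mathcal F$ if its class lies in the image of $K_0(\mathcal F)$. Thus (3) implies $E\in\mathcal F$, and (2) follows from Theorem~\ref{thm:finite}. The last assertion holds because $E\oplus\Sigma^{1,0}E$ has class zero.
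\end{proof}

\begin{thebibliography}{MVW}

\bibitem[ADF]{ADF} A. Asok, B. Doran, J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), 1890--1925.

\bibitem[AD{\O}]{ADO} A. Asok, A. Dubouloz, P. A. {\O}stv{\ae}r, \emph{Geometric models for algebraic suspensions}, Int. Math. Res. Not. (2023).

\bibitem[AHW]{AHW} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, I: Vector bundles}, Duke Math. J. \textbf{166} (2017), 1923--1953.

\bibitem[Ay]{Ay} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}, Ast\'erisque \textbf{314--315} (2007).

\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics, 2019.

\bibitem[DP]{DP} C. De Concini, C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. \textbf{1} (1995), 459--494.

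\bibitem[Ha]{Ha} A. Hattori, \emph{Topology of $\mathbb C^n$ minus a finite number of affine hyperplanes in general position}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{22} (1975), 205--219.

\bibitem[Ho]{Ho} M. Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. \textbf{305} (2017), 197--279.

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341}, Springer, 1973, 293--316.

\bibitem[KZ]{KZ} S. Kaliman, M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem[LS]{LS} T. Lam, D. Speyer, \emph{Cohomology of cluster varieties, I: Locally acyclic case}, Algebra Number Theory \textbf{16} (2022), 179--230.

\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France \textbf{131} (2003), 527--551.

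\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monographs \textbf{2}, Amer. Math. Soc., 2006.

\bibitem[MV]{MV} F. Morel, V. Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999), 45--143.

\bibitem[Sp]{Sp} T. A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984), 271--282.

\bibitem[Th]{Th} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997), 1--27.

\bibitem[Vo]{Vo} V. Voevodsky, \emph{$\A^1$-homotopy theory}, Doc. Math., Extra Vol. ICM 1998, I, 579--604.

\end{thebibliography}
\end{document}
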